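# Non-existence and degree theory for Yamabe metrics on conical four-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Yamabe problem on four-orbifolds can be unsolvable however many singular points are present, even if they all have the same link. For all large $k_1,\dots,k_l$, with a threshold independent of $l$, we exhibit self-dual orbifolds with groups $\mathbb Z_{k_1},\dots,\mathbb Z_{k_l}$ and no conformal metric of constant scalar curvature. The case $l=1$ answers, with finitely many exceptions, a question of Viaclovsky on LeBrun's negative mass metrics. For arbitrary groups, under a nondegeneracy condition, we identify the Leray–Schauder degree of the problem with the reduced Euler characteristic of a finite simplicial complex. This gives a general existence theorem.

*Key words:* singular Yamabe problem, orbifolds, self-dual metrics, collapsing, degree theory.

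**MSC 2020:** 53C18, 53C21, 58J60, 35B44.

## 1. Introduction

We study the Yamabe problem on a closed four-dimensional orbifold $(M,g)$ with isolated singular points $P_1,\dots,P_l$. Near $P_i$ the metric is the quotient of a smooth metric on a ball by a nontrivial finite group $\Gamma_i<O(4)$ acting freely on $S^3$. Thus $P_i$ is a conical point with link $S^3/\Gamma_i$.

A *Yamabe metric* is any conformal orbifold metric of constant scalar curvature, minimizing or not. Set $\mathcal L_g=-\Delta_g+R_g/6$. Only the case $\mathcal L_g>0$ is in question. There, Yamabe metrics $u^2g$ correspond up to scaling to solutions of
$$\mathcal L_gu=u^3,\qquad u>0.\tag{$\mathcal Y$}$$
Weak $W^{1,2}$ solutions are smooth in the uniformizing charts.

On smooth manifolds $(\mathcal Y)$ is always solvable, by the work of Yamabe, Trudinger, Aubin and Schoen; see [LP]. On orbifolds, a minimizer exists when the Yamabe constant lies below the energy of a bubble at a point of largest isotropy [AB, ACM]. This happens if the mass at such a point is positive [JV]. The locally conformally flat case is solved in [W]. However, the mass at a singular point can be negative, as LeBrun's scalar-flat ALE metrics on $\mathcal O(-k)$, $k\ge3$, show [L88].

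Using Obata's argument, Viaclovsky proved that compactified non-flat hyperkähler ALE spaces and certain weighted projective spaces carry no Yamabe metric [V10, V13]. These examples are conformal to Ricci-flat ALE spaces, so they have a single point of largest isotropy, and its mass is zero. For LeBrun's metrics he excluded $SU(2)$-invariant solutions and asked whether there are others. The question is raised again in [V13] and in [JV, Remark 1.19].

In the opposite direction, Freguglia, Malchiodi and Malizia [FMM] proved by min-max that a Yamabe metric exists whenever $l\ge2$ and all links are $S^3/\mathbb Z_2$. They use the fact that two singular bubbles then have the energy of one regular bubble, and they leave other links open. One might expect two points of largest isotropy always to force a mountain-pass solution. Our main result shows that they do not.

**Theorem 1.1.** *There exists $k_0$ with the following property. For every $l\ge1$ and all integers $k_1,\dots,k_l\ge k_0$, there is a closed self-dual four-orbifold with positive Yamabe constant and exactly $l$ singular points, with links $S^3/\mathbb Z_{k_1},\dots,S^3/\mathbb Z_{k_l}$, which admits no Yamabe metric. For $l=1$, the conformal compactification of LeBrun's negative mass metric on $\mathcal O(-k_1)$ is such an orbifold.*

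Our second result says what replaces the number of singular points in an existence theorem for arbitrary groups. Let $G_i$ be the Green's function of $\mathcal L_g$ with pole $P_i$, normalized by $G_i\sim d(\cdot,P_i)^{-2}$. Let $A_i$ be its constant term in conformal normal coordinates, a positive multiple of the mass at $P_i$. With $\nu_i=|\Gamma_i|^{-1}$, define the symmetric matrix
$$\mathsf M_{ii}=\nu_iA_i,\qquad \mathsf M_{im}=\nu_i\,G_m(P_i)\quad(m\ne i).$$
For $\emptyset\neq I\subset\{1,\dots,l\}$, let $\mu_I$ be the largest eigenvalue of the principal submatrix $\mathsf M_I$. Its sign is conformally invariant, and $\mathcal K=\{I:\mu_I<0\}$ is a simplicial complex, possibly empty.

**Theorem 1.2.** *Let $(M,g)$ be a closed four-orbifold with $l\ge1$ isolated singular points and $\mathcal L_g>0$. Assume that $\mu_I\ne0$ for all $I$. Then the set of solutions of $(\mathcal Y)$ is compact in $C^2$, and its Leray–Schauder degree is $\chi(\mathcal K)-1$. In particular, a Yamabe metric exists whenever $\chi(\mathcal K)\neq1$.*

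**Remark 1.3.** (a) The threshold $k_0$ comes from a compactness argument and is not explicit. The orders $3\le k<k_0$ remain open, both for Viaclovsky's question and for the extension of [FMM].

(b) If all masses are positive, then $\mathcal K=\emptyset$ and existence is known from [JV]. The new cases are those with negative masses. For instance, if $A_1,A_2<0$ and the other masses are positive, a solution exists as soon as $\mathsf M_{12}^2>\mathsf M_{11}\mathsf M_{22}$. By Example 6.1, the condition $\chi(\mathcal K)\ne1$ cannot be dropped for any $l$.

(c) The matrix and the counting method in Theorem 1.2 are modelled on the prescribed scalar curvature problem in dimension four [Li, BCCH].

We now describe the proof of Theorem 1.1. The examples are LeBrun's monopole orbifolds [L91] with collinear monopoles of large multiplicity, and they are collapsed along circle fibres. The exponent $3$ is Sobolev-critical in dimension four. In dimension three it is the largest $p$ for which $-\Delta w\ge w^p$ has no positive entire solution. This coincidence takes the place of Obata's identity.

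We use it twice. Together with an explicit formula for the mass at regular points, it shows that solutions are small on the scale of the fibres, and hence circle-invariant. It then shows that the necks between the singular points cannot carry a solution. Any solution must therefore be dominated by its part near one singular point, and a Pohozaev identity rules this out.

The paper is organized as follows. Section 2 collects preliminary facts. Section 3 identifies the limit spaces and computes their Green's functions. Section 4 proves the symmetry of solutions, Section 5 proves Theorem 1.1, and Section 6 proves Theorem 1.2. We pass to subsequences without further notice.

## 2. Preliminary facts

### 2.1. LeBrun's orbifolds

Let $\mathbb H$ be hyperbolic three-space, with upper half-space coordinates $(\zeta,z)\in\mathbb R^2\times(0,\infty)$. Write $\rho=\rho_p$ for the distance from a point $p$, and let $\Phi_p=(e^{2\rho_p}-1)^{-1}$, so that $\Delta\Phi_p=-2\pi\delta_p$. Given distinct *monopoles* $p_1,\dots,p_l\in\mathbb H$ and integers $k_i\ge2$, put
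$$V=1+\sum_ik_i\Phi_{p_i},\qquad g_0=Vg_{\mathbb H}+V^{-1}\omega^2 .$$
Here $\omega$ is a connection form with $d\omega=*dV$ on a circle bundle over $\mathbb H\setminus\{p_i\}$, with fibre coordinate $\theta\in\mathbb R/2\pi\mathbb Z$.

We recall some facts from [L91] and [V10, §§2–3]. Adding a point $P_i$ over each $p_i$ and a two-sphere $\Sigma$ over $\partial\mathbb H$ gives a closed self-dual orbifold $M$. The metric $g_0$ is a smooth orbifold metric near $P_i$, with link $S^3/\mathbb Z_{k_i}$. In any half-space coordinates, $z^2g_0$ extends smoothly across $\Sigma$, with $(z,\theta)$ as normal polar coordinates. For $l=1$, $M$ is the compactification of LeBrun's metric on $\mathcal O(-k_1)$. Finally, $R_{g_0}=-6/V$.

If $\Delta^\omega$ denotes the horizontal lift of $\Delta_{\mathbb H}$, equation $(\mathcal Y)$ for $g_0$ becomes
$$-\Delta^\omega u-V^2\partial_\theta^2u-u=Vu^3.\tag{2.1}$$
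The metric $\cosh^{-2}(\rho)\,g_0$ is smooth on $M$ and has scalar curvature $12/V$, so the Yamabe constant is positive. By a *solution on $M$* we mean a positive solution of (2.1) such that $u^2g_0$ is a smooth orbifold metric on $M$. In particular $u=O(e^{-\rho})$.

We denote by $\mathcal C$ the convex hull of the monopoles and by $\varrho$ the distance from $\{p_i\}$. We also use the metric
$$g^*=(V-1)g_0 .$$
It is smooth and complete on $M\setminus\{P_i\}$, with asymptotically cylindrical ends.

### 2.2. Two lemmas on hyperbolic space

Given a function $v$ on $\mathbb H$, regard $w=v/z$ as a function on $\mathbb R^2\times\mathbb R^2$, with $z$ the radius in the second factor. Then
$$-\Delta_{\mathbb H}v-v=-z^3\Delta_{\mathbb R^4}w.\tag{2.2}$$
The minimal fundamental solution of $-\Delta_{\mathbb H}-1$ is $E(x,y)=(4\pi\sinh d(x,y))^{-1}$. By (2.2) and the Hardy–Littlewood–Sobolev inequality on $\mathbb R^4$,
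$$\|E*f\|_{L^4(\mathbb H)}\le C\|f\|_{L^{4/3}(\mathbb H)}.\tag{2.3}$$

The following Liouville property is classical in nature; compare [GS].

**Lemma 2.1.** *Let $c>0$. There is no positive $C^2$ solution of $-\Delta w\ge cw^3$ on $\mathbb R^3$, nor of $-\Delta v-v\ge cz^2v^3$ on $\mathbb H$.*

*Proof.* In the second case, $w=v/z$ satisfies $-\Delta w\ge cz^2w^3$ on $\mathbb R^4\setminus\{z=0\}$. It extends as a superharmonic function across the polar set $\{z=0\}$, so it dominates the Newtonian potential of $cz^2w^3$.

Set $m(R)=\int_{B_R}z^2w^3$. Then $w\ge c'm(R)R^{-2}$ on $\partial B_R$, and hence $m'\ge c''m^3/R$. Thus $m^{-2}+2c''\log R$ is nonincreasing, which is absurd. The first case is the same, with $m(R)=\int_{B_R}w^3$ and $w\ge c'm(R)/R$. ∎

**Lemma 2.2.** *Let $W=\epsilon+\sum_ia_i\Phi_{p_i}$ with $\epsilon,a_i\ge0$. Let $v>0$ solve $-\Delta v-v=Wv^3$ on $\mathbb H\setminus\{p_i\}$, with spherical means $O(e^{-\rho})$ as $\rho\to\infty$.*

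*(a) We have $v=E*(Wv^3)+\sum_ib_iE(\cdot,p_i)$ with $b_i\ge0$.*

*(b) Assume also that $a_i>0$ and $v=O(e^{-\rho})$ at infinity. Let $\Pi$ be an open half-space whose closure contains no $p_i$, and let $x^*$ be the reflection of $x$ in $\partial\Pi$. Then $v(x)\le v(x^*)$ for $x\in\Pi$.*

*Proof.* (a) The Riesz decomposition gives the formula up to an entire solution $v_0\ge0$ of $-\Delta v_0=v_0$. The spherical means of $v_0$ about $p$ are $v_0(p)\rho/\sinh\rho$, so $v_0=0$.

(b) We use moving planes in the integral form of [CLO]. Let $\Pi_s\subset\Pi_0=\Pi$, $s\ge0$, be the half-spaces obtained by translating $\Pi$ along a geodesic orthogonal to $\partial\Pi$. Let $x^s$ denote the reflection in $\partial\Pi_s$, and set $\phi_s(x)=(v(x)-v(x^s))_+$ on $\Pi_s$. By (a), for $x\in\Pi_s$,
$$v(x)-v(x^s)\le\int_{\Pi_s}\big(E(x,y)-E(x^s,y)\big)\big((Wv^3)(y)-(Wv^3)(y^s)\big)\,dy.\tag{2.4}$$
The kernel lies between $0$ and $E(x,y)$, and $W(y)<W(y^s)$. Hence $\phi_s\le E*(3Wv^2\phi_s)$, and (2.3) gives
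$$\|\phi_s\|_{L^4}\le C\,\|Wv^2\|_{L^2(\{\phi_s>0\})}\,\|\phi_s\|_{L^4}.$$
Since $v\in L^4(\Pi)$ and $W$ is bounded on $\Pi$, we get $\phi_s=0$ for large $s$.

If $\phi_{s_0}=0$, then (2.4) gives $v(x)<v(x^{s_0})$ on $\Pi_{s_0}$. By dominated convergence, $\|Wv^2\|_{L^2(\{\phi_s>0\})}\to0$ as $s\to s_0$, so $\phi_s=0$ for $s$ near $s_0$. The set of $s$ with $\phi_s=0$ is therefore open. It is also closed, so it contains $0$. ∎

### 2.3. Blow-up points

Let $h>0$ solve $\mathcal L_gh=0$ on a punctured neighbourhood of a point $x$ in a four-manifold, with $h\sim ar^{-2}$, $a>0$. The constant term of $h/a$ in conformal normal coordinates has a conformally invariant sign [LP]. In any metric of the conformal class it is given by
$$A(h)=\lim_{r\to0}\Big[a^{-1}h(\exp_xre)-r^{-2}-\tfrac1{12}\mathrm{Ric}(e,e)+\tfrac1{72}R_g\Big],\tag{2.5}$$
uniformly in the unit vector $e$. Indeed, the curvature terms vanish in conformal normal coordinates. They equal $-\frac16$ times the Schouten tensor, whose transformation law compensates that of $r^{-2}$.

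We use the following known result; see [Ma], and also [KMS, §§5–8].

**Theorem 2.3.** *Let $g_j\to g$ smoothly on a four-dimensional ball, and let $w_j>0$ solve $\mathcal L_{g_j}w_j=w_j^3$. Let $x_j\to x$ be an isolated blow-up point: $x_j$ is a local maximum, $w_j(x_j)\to\infty$, and $w_j\le C/d(\cdot,x_j)$ on a fixed neighbourhood of $x$. Then, along a subsequence, $w_j(x_j)w_j\to h$ in $C^2_{loc}$ of a punctured neighbourhood of $x$. The limit is a positive solution of $\mathcal L_gh=0$ with a pole at $x$, and $A(h)\le0$.*

We also need Schoen's separation argument on varying manifolds. The selection of points below follows [DH].

**Lemma 2.4.** *Let $(X_j,g_j)$ be complete four-manifolds which subconverge smoothly for every choice of base points. Let $w_j>0$ solve $\mathcal L_{g_j}w_j=w_j^3$ and tend to zero at infinity. If $\max w_j=w_j(x_j)\to\infty$, then $x_j$ is an isolated blow-up point.*

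*Proof.* We build a set $S_j$ of critical points of $w_j$. Start with $x_j$. As long as possible, add a highest critical point $y$ among those with $w_j(y)\ge1$ and $d(y,S_j)w_j(y)\ge1$. The process stops because $\{w_j\ge1\}$ is compact. For distinct $x,y\in S_j$ we have $d(x,y)w_j(x)\ge1$. Moreover,
$$\min\{1,d(\cdot,S_j)\}\,w_j\le C .$$
Otherwise, rescaling at a maximum point of the left-hand side gives in the limit a positive solution of $-\Delta w=w^3$ on $\mathbb R^4$. By [CGS] this is a standard bubble. Its nondegenerate maximum produces a critical point that could have been added to $S_j$.

It now suffices to bound from below the least distance between two points of $S_j$. Suppose that it is attained by $a_j,b_j$ and tends to zero, and rescale so that $d(a_j,b_j)=1$. The manifolds converge to $\mathbb R^4$, and $S_j$ converges to a discrete set $S$ containing $a\neq b$. The rescaled solutions satisfy $w_j(a_j),w_j(b_j)\ge1$, and $w_j\le C/d(\cdot,S_j)$ on compact sets.

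Let $c_j\in S_j$ converge to $c$. The Harnack inequality on annuli and the minimum principle give $w_j\le Cw_j(c_j)$ near $c$. So either $w_j$ is bounded near $c$, or $w_j(c_j)\to\infty$. In the second case, by [CGS], $c_j$ is a local maximum and hence an isolated blow-up point.

The first alternative cannot hold at every point of $S$, since a bubble has only one critical point. Theorem 2.3 and the Harnack inequality then give $w_j\to0$ away from $S$, which forces blow-up at both $a$ and $b$. Consequently $w_j(a_j)w_j$ converges to a positive harmonic function on $\mathbb R^4\setminus S$ with poles at $a$ and $b$. Its constant term at $a$ is positive, contradicting Theorem 2.3. ∎

## 3. The Green's function on the limit spaces

### 3.1. The limit spaces

Let $N=\mathbb R^2\times\mathbb R^2$ carry the complete scalar-flat metric $z^2g_0$ associated with $V=1+z^2$, namely
$$g_N=V(|d\zeta|^2+dz^2)+V^{-1}z^2(d\theta+\zeta_1d\zeta_2-\zeta_2d\zeta_1)^2 .$$

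**Lemma 3.1.** *Let $M_j$ be LeBrun orbifolds with $\min_ik_i\to\infty$ and $\inf_{\mathcal C}V\to\infty$. For any base points $x_j$, the manifolds $(M_j\setminus\{P_i\},g^*,x_j)$ subconverge smoothly to the flat $\mathbb R^3\times(\mathbb R/2\pi\mathbb Z)$ or to $(N,g_N)$.*

*Proof.* Suppose first that $V(x_j)\to\infty$. Since $V\ge ck_i/\rho_{p_i}$ where $\rho_{p_i}\le1$, we also have $V(x_j)\min\{1,\varrho(x_j)\}\to\infty$. In the metric $V(x_j)^2g_{\mathbb H}$, the function $V/V(x_j)$ is then positive and harmonic on balls whose radii tend to infinity. Hence it converges smoothly to $1$. In this metric $d\omega=*d(V/V(x_j))\to0$. Since $g^*=V(V-1)g_{\mathbb H}+(1-V^{-1})\omega^2$, the limit is $\mathbb R^3\times S^1$.

Suppose now that $V(x_j)$ is bounded, where $V=1$ on $\Sigma$. On the geodesic from the projection of $x_j$ to the nearest point of $\mathcal C$, choose $o_j$ with $V(o_j)=\max\{2,V(x_j)\}$. Since $k_i\to\infty$, we have $\varrho(o_j)\to\infty$. The Harnack inequality and $\inf_{\mathcal C}V\to\infty$ then give $d(o_j,\mathcal C)\to\infty$.

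Choose coordinates in which $o_j=(0,1)$ and $x_j$ lies over $(0,z_j)$ with $0\le z_j\le1$, the geodesic being the $z$-axis. By convexity, $\mathcal C\subset\{|\zeta|^2+z^2\ge T_j^2\}$ with $T_j\to\infty$. For $p=(\zeta_0,z_0)$,
$$\Phi_p=\tfrac12\big((1-\xi^2)^{-1/2}-1\big),\qquad \xi=\frac{2zz_0}{|\zeta-\zeta_0|^2+z^2+z_0^2}.$$
Therefore $(V-1)/z^2$ is a smooth function of $(\zeta,z^2)$, up to $z=0$, and converges smoothly on compact sets to a constant $c\ge1$. A dilation makes $c=1$.

The closed form $*dV$ is likewise smooth and convergent in the variables $(\zeta,z^2)$. The Poincaré lemma gives gauges $\omega=d\theta+\beta_j$ with $\beta_j$ convergent in the same sense. The forms $z\,dz$, $z^2d\theta$ and $dz^2+z^2d\theta^2$ are smooth on $\mathbb R^2$, so $g^*\to g_N$ smoothly. ∎

### 3.2. Positivity of the mass

**Proposition 3.2.** *Let $X$ be $\mathbb R^3\times S^1$ or $N$, and let $x\in X$. There is a positive harmonic function $G$ on $X\setminus\{x\}$ with $G\sim d(\cdot,x)^{-2}$ near $x$, $G\to0$ at infinity, and $A(G)>0$.*

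*Proof.* On $\mathbb R^3\times S^1$, the method of images gives $A(G)=\sum_{m\ne0}(2\pi m)^{-2}>0$.

Let $X=N$, and suppose first that $x\in\{z=0\}$. Translations in $\zeta$ lift to isometries, so we may take $x=0$. By (2.2), $G=(|\zeta|^2+z^2)^{-1}$ is harmonic. The two coordinate planes are totally geodesic. On $\{z=0\}$ we have $G-r^{-2}=0$. On $\{\zeta=0\}$ we have $r=z+z^3/6+O(z^5)$, so $G-r^{-2}\to1/3$. Averaging (2.5) over the four coordinate directions and using $R_{g_N}=0$ gives $A(G)=1/6$.

Suppose now that $z(x)>0$. We work with $g_0$ and use a hyperbolic analogue of Page's formula [Pa]; see also [At]. Take polar coordinates on $\mathbb H$ about the projection of $x$, and the radial gauge $\omega=d\theta+\beta$ with $\theta(x)=0$. Let $\ell=\int_0^\rho V\,d\rho'$, integrated along rays. Set
$$\mathcal G=\frac{\sinh\ell}{2\sinh\rho\,(\cosh\ell-\cos\theta)}=\frac1{2\sinh\rho}\sum_{m\in\mathbb Z}e^{-|m|\ell+im\theta}.\tag{3.1}$$

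A subscript $S$ will refer to the unit two-sphere. Integrating $d\beta=*dV$ and $\Delta V=0$ along rays gives
$$\beta=\pm *_Sd_S\ell,\qquad \sinh^2\!\rho\;\partial_\rho V+\Delta_S\ell=0 .$$
In particular $\beta$ is divergence-free on spheres, orthogonal to $d_S\ell$, and of the same length. For $f=e^{-|m|\ell+im\theta}$ it follows that
$$(\Delta^\omega+V^2\partial_\theta^2+1)\frac f{\sinh\rho}=\Big(m^2V^2-|m|\partial_\rho V-\frac{|m|\Delta_S\ell}{\sinh^2\rho}-m^2V^2\Big)\frac f{\sinh\rho}=0 .$$
The closed expression in (3.1) is smooth away from $x$, because $\ell/\rho$ is smooth. Hence $\mathcal L_{g_0}\mathcal G=0$ away from $x$, and $\mathcal G\sim d_{g_0}(\cdot,x)^{-2}$.

Since $\ell\ge\rho$, we have $\mathcal G\le C/\cosh\rho$ for $\rho\ge1$. So $G=\mathcal G/(z(x)z)$ is bounded near $\{z=0\}$, extends harmonically across this plane, and tends to zero at infinity.

We evaluate (2.5) for $g_0$ along the fibre through $x$. On it,
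$$\mathcal G=\frac V{2(1-\cos\theta)}=\frac V{\theta^2}+\frac V{12}+o(1).$$
The fibre has arc length $s=V^{-1/2}\theta$ and geodesic curvature $\kappa=\frac12V^{-3/2}|dV|_{\mathbb H}$. Thus $r^2=s^2-\kappa^2s^4/12+o(s^4)$, and $\mathcal G-r^{-2}\to(V-\kappa^2)/12$.

For the Killing field $\partial_\theta$, both $\frac12\Delta|\partial_\theta|^2$ and $|\nabla\partial_\theta|^2$ equal $V^{-4}|dV|_{\mathbb H}^2$. Bochner's formula gives $\mathrm{Ric}(\partial_\theta,\partial_\theta)=0$. Using $R_{g_0}=-6/V$ and $|dV|_{\mathbb H}=2(V-1)$, we conclude that
$$A(\mathcal G)=\frac1{12}\Big(V-\frac1V-\frac{|dV|^2_{\mathbb H}}{4V^3}\Big)=\frac{(V-1)(V^3+V^2-V+1)}{12V^3}>0 .\qquad∎$$

## 4. Symmetry of solutions

**Proposition 4.1.** *There is an absolute constant $D_0$ with the following property. If $k_i\ge D_0$ for all $i$ and $V\ge D_0$ on $\mathcal C$, then every solution on $M$ is independent of $\theta$ and satisfies*
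$$3u^2\le V-1.\tag{4.1}$$

*Proof.* Suppose that no constant ensures (4.1). Then there are orbifolds $M_j$ as in Lemma 3.1, with solutions $u_j$, such that $w_j=u_j/\sqrt{V-1}$ has maximum greater than $3^{-1/2}$. This function solves $\mathcal L_{g^*}w_j=w_j^3$ and tends to zero at the points $P_i$. Let $x_j$ be a maximum point, and let $(X,x)$ be the limit given by Lemma 3.1.

If $w_j(x_j)$ is bounded, the $w_j$ converge to a positive solution of $-\Delta w=w^3$ on $X$. Let $\bar w$ be its average in $\theta$. By Jensen's inequality, either $-\Delta\bar w\ge\bar w^3$ on $\mathbb R^3$, or $v=z\bar w$ satisfies $-\Delta v-v\ge(1+z^2)v^3$ on $\mathbb H$. Both contradict Lemma 2.1.

If $w_j(x_j)\to\infty$, Lemma 2.4 and Theorem 2.3 give $w_j(x_j)w_j\to h$ near $x$, with $h\sim ar^{-2}$ and $A(h)\le0$. The functions $w_j(x_j)w_j$ are positive supersolutions of $\mathcal L_{g^*}$, and these operators converge to $-\Delta$. Apply the maximum principle on $\Omega\setminus B_\eta(x)$, with $\Omega\subset X$ a compact domain. Letting $j\to\infty$ and then $\eta\to0$, we obtain near $x$
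$$h\ge a\Big(G-\sup_{\partial\Omega}G\Big),$$
with $G$ as in Proposition 3.2. Exhausting $X$ gives $h\ge aG$. Hence $A(h)\ge A(G)>0$, a contradiction. This proves (4.1).

Now let $\dot u=\partial_\theta u$. Near $\Sigma$ the function $u/z$ is smooth and $\partial_\theta$ vanishes on $\Sigma$, so $\dot u$ and its $g_0$-gradient are $O(z^2)$. We may therefore differentiate (2.1), multiply by $\dot u$ and integrate by parts with respect to $dv_{\mathbb H}\,d\theta$. By (4.1),
$$\int\big(|\nabla^\omega\dot u|^2-\dot u^2\big)+\int V^2(\partial_\theta\dot u)^2=3\int Vu^2\dot u^2\le\int V(V-1)\dot u^2 .$$
The first integral is nonnegative. Indeed, $\phi=(\int\dot u^2d\theta)^{1/2}$ satisfies $|\nabla\phi|^2\le\int|\nabla^\omega\dot u|^2d\theta$, and the bottom of the spectrum of $\mathbb H$ is $1$. The second integral is at least $\int V^2\dot u^2$, by Wirtinger's inequality on the fibres. Hence $\dot u=0$. ∎

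## 5. The non-existence argument

We prove the following more precise statement.

**Theorem 5.1.** *There is an absolute constant $D$ with the following property. Suppose that $p_1,\dots,p_l$ lie in this order on a geodesic $\gamma$, and that*
$$k_i\ge D,\qquad D\max\Big\{\frac{k_i}{k_{i+1}},\frac{k_{i+1}}{k_i}\Big\}\le e^{2d(p_i,p_{i+1})}\le\frac{k_ik_{i+1}}{D^2}\tag{$H_D$}$$
*for all relevant $i$. Then there is no solution on $M$.*

Such distances can be chosen whenever all $k_i\ge D^{3/2}$. So Theorem 1.1 follows, with $k_0=D^{3/2}$.

### 5.1. A priori estimates

Assume $(H_D)$ with $D\ge\max\{D_0,2\}$, and let $u$ be a solution on $M$. The constants in this subsection are independent of $D$, $l$, the $k_i$, the $p_i$ and $u$.

The upper bound in $(H_D)$ gives $V\ge D$ on the segment $\mathcal C$. By Proposition 4.1, $u$ satisfies (4.1) and descends to a solution of
$$-\Delta u-u=qu\quad\text{on }\mathbb H\setminus\{p_i\},\qquad q=Vu^2 .$$

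Let $r$ be the distance from $\gamma$, let $t$ be the arc-length coordinate of the projection onto $\gamma$, and set $t_i=t(p_i)$ and $\sigma=1/\cosh r$. Then $\cosh\rho_{p_i}=\cosh r\cosh(t-t_i)$. The lower bound in $(H_D)$ gives
$$k_me^{-2|t_m-t_i|}\le D^{-|m-i|}k_i,\qquad |t_m-t_i|\ge\tfrac12|m-i|\log D.\tag{5.1}$$
Summing geometric series, we obtain
$$V-1\le C\max_ik_i\Phi_{p_i}\quad\text{on }\{\varrho\ge1\}.\tag{5.2}$$

**Lemma 5.2.** *We have $q\le C(1+\varrho^{-2})$. Moreover, there is an absolute constant $\varrho_0\ge1$ such that $q\le\frac1{32}\sigma^{1/2}$ on $\{\varrho\ge\varrho_0\}$.*

*Proof. Step 1.* Fix $x$, and let $B$ be the ball of radius $b=\frac12\min\{1,\varrho(x)\}$ about $x$. In the metric $b^{-2}g_{\mathbb H}$, the function $v=b\sqrt{V(x)}\,u$ solves
$$-\Delta v=b^2v+\frac V{V(x)}v^3\quad\text{on }B.$$
By the Harnack inequality, $V/V(x)$ is bounded in $C^1$ and bounded away from zero. If $v(x)$ were not uniformly bounded, rescaling at a maximum point of $d(\cdot,\partial B)\,v$ would give a positive solution of $-\Delta v=cv^3$ on $\mathbb R^3$. This contradicts Lemma 2.1, and proves the first bound.

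*Step 2.* We claim that $q\to0$ uniformly as $\varrho\to\infty$. Otherwise there are solutions and points $x_j$ with $\varrho(x_j)\to\infty$ and $q(x_j)\ge\eta>0$. By (4.1), $V(V-1)\ge3\eta$ at $x_j$. By (5.2), some monopole therefore satisfies $k_i\Phi_{p_i}(x_j)\ge cV(x_j)$, with $c=c(\eta)>0$.

Choose coordinates with $x_j=(0,1)$ and with this monopole on the $z$-axis above $x_j$. Then $V/V(x_j)$ converges locally to a function $V_\infty\ge cz^2$. By Step 1, $\sqrt{V(x_j)}\,u$ converges locally to a positive solution of $-\Delta v-v=V_\infty v^3$ on $\mathbb H$. This again contradicts Lemma 2.1.

*Step 3.* We claim that $q\le C\sigma$ on $\{\varrho\ge1\}$. Let $s=d(x,\mathcal C)\ge r(x)$. By Step 1 we may assume $s\ge1$. Let $y$ be the point at distance $1$ from $\mathcal C$ on the shortest segment from $\mathcal C$ to $x$. Lemma 2.2(b), applied to the bisector of $x$ and $y$, gives $u(x)\le u(y)$.

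By convexity, $d(x,p_i)\ge d(y,p_i)+s-C$, so $V(x)-1\le Ce^{-2s}V(y)$. Hence
$$(V-1)u^2(x)\le Ce^{-2s}q(y)\le Ce^{-2s}.$$
By (4.1), $3u^4\le(V-1)u^2$. Therefore $q=(V-1)u^2+u^2\le Ce^{-s}\le C\sigma$ at $x$.

The geometric mean of the bounds in Steps 2 and 3 gives the second assertion. ∎

Set $\Omega=\{\varrho>\varrho_0\}$, $\Theta=\max_{\partial\Omega}u$, and $\psi_i=e^{-|t-t_i|/2}(4\sigma-\sigma^{3/2})$.

**Lemma 5.3.** *We have $u\le C\,\Theta\sum_i\psi_i$ on $\Omega$.*

*Proof.* On functions of $(t,r)$ we have $\Delta=\partial_r^2+(\coth r+\tanh r)\partial_r+\sigma^2\partial_t^2$. Hence
$$(-\Delta-1)(e^{\pm t/2}\sigma^\beta)=e^{\pm t/2}\sigma^\beta\big[(\beta^2-\tfrac14)\sigma^2-(\beta-1)^2\big].$$
Take $\beta=1$ and $\beta=3/2$, and recall that a minimum of supersolutions is a supersolution. We find that $\psi=\sum_i\psi_i$ satisfies, weakly,
$$(-\Delta-1)\psi\ge\tfrac1{16}\sigma^{1/2}\psi .$$

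Since $\psi_i\ge3/\cosh\rho_{p_i}$, the number $\Lambda=\sup_\Omega u/\psi$ is finite, and $\Lambda_0=\max_{\partial\Omega}u/\psi\le C\Theta$. By Lemma 5.2,
$$(-\Delta-1)u\le\tfrac\Lambda2(-\Delta-1)\psi\quad\text{on }\Omega.$$
Thus $u-\max\{\Lambda_0,\Lambda/2\}\psi$ is a subsolution of $-\Delta-1$, nonpositive on $\partial\Omega$. At infinity its positive part is negligible compared with the positive solution $\rho/\sinh\rho$. The maximum principle gives $\Lambda\le\max\{\Lambda_0,\Lambda/2\}$, so $\Lambda\le\Lambda_0$. ∎

### 5.2. Proof of Theorem 5.1

Suppose that there are solutions $u_j$ under $(H_{D_j})$, with $D_j\to\infty$. Choose $i=i(j)$ so that $\Theta_j$ is attained on $\partial B_{\varrho_0}(p_i)$. After an isometry, $p_i=p$ and $\gamma$ are fixed, and $t_i=0$. The functions $v_j=u_j/\Theta_j$ solve
$$-\Delta v_j-v_j=\alpha_jW_jv_j^3,\qquad W_j=V/k_i,\quad\alpha_j=k_i\Theta_j^2 .$$
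By (5.1), $W_j-\Phi_p\to0$ in $C^1_{loc}(\mathbb H)$.

**The limit is radial.** By Lemma 5.2 and the Harnack inequality, $\alpha_j\to\alpha\ge0$ and $v_j\to v>0$ in $C^2_{loc}(\mathbb H\setminus\{p\})$, where
$$-\Delta v-v=\alpha\Phi_pv^3 .$$
We make no claim about the behaviour of $v$ at $p$. By Lemma 5.3 and (5.1), $v\le C\sigma e^{-|t|/2}$ outside $B_{\varrho_0}(p)$.

If $\vartheta$ is the angle from $\gamma$ at $p$, then $\sinh r=\sinh\rho\sin\vartheta$. So the spherical means of $\sigma$ are $O(e^{-\rho})$, and Lemma 2.2(a) applies to $v$. We also have $v\le Ce^{-\rho/2}$ at infinity, hence $\Phi_pv^3\le Ce^{-7\rho/2}$. For radial $F$,
$$(E*F)(\rho)=\frac1{\sinh\rho}\int_0^\infty\min\{\rho,\rho'\}F(\rho')\sinh\rho'\,d\rho' .$$
The representation formula therefore gives $v=O(e^{-\rho})$ at infinity.

If $\alpha=0$, then $v$ is a multiple of $E(\cdot,p)$. If $\alpha>0$, apply Lemma 2.2(b) to half-spaces whose boundaries approach a plane through $p$, from either side. In both cases $v$ is radial.

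The function $f=v\sinh\rho$ is then positive and bounded, and satisfies $-f''=\alpha\Phi_pf^3/\sinh^2\rho$. So it is concave, and
$$f\to f_\infty>0,\qquad f'=O(e^{-4\rho})\qquad\text{as }\rho\to\infty.\tag{5.3}$$

**A Pohozaev identity.** Write $s=\sinh\rho$, $f_j=sv_j$ and $Q_j=\alpha_jW_j/s^2$, and let a prime denote $\partial_\rho$. Then
$$-f_j''-s^{-2}\Delta_Sf_j=Q_jf_j^3 .$$
Let $a(\rho)=\rho+\rho^2/6$. Multiply by $af_j'-\frac12a'f_j$ and integrate over $(0,T)\times S^2$. Since $a'''=0$, we obtain
$$B_j(T)=\int_0^T\!\!\int_{S^2}\Big[\frac{(a^3Q_j)'}{4a^2}f_j^4-\frac1s\Big(\frac as\Big)'|\nabla_Sf_j|^2\Big],\tag{5.4}$$
where
$$B_j(T)=\int_{\{T\}\times S^2}\Big[\frac a2f_j'^2-\frac{a'}2f_jf_j'+\frac1{12}f_j^2-\frac a{2s^2}|\nabla_Sf_j|^2+\frac{aQ_j}4f_j^4\Big].$$
There is no boundary term at $\rho=0$. Indeed, $u_j$ is smooth in the uniformizing chart and has a critical point at $P_i$. So $u_j$ and $|\nabla u_j|_{\mathbb H}$ are bounded near $p$ for each $j$.

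By (5.3) we can fix $T$ so large that $\lim_jB_j(T)>0$. We show that the right-hand side of (5.4) has nonpositive upper limit.

We have $a^3Q_j=\alpha_j(a/s)^3\,sW_j$, and $s\Phi_p=e^{-\rho}/2$. Also $(\log(a/s))'\le1/6$. Therefore
$$(\log a^3Q_j)'\le\tfrac12-1+o(1)<0$$
uniformly on $(0,T]\times S^2$, and the first term in (5.4) is negative.

Next, $(a/s)'>0$ on some interval $(0,\rho_1]$, where the second term is nonpositive. On $[\rho_1,T]$ the second term tends to zero, because $v$ is radial.

This contradiction proves Theorem 5.1, and with it Theorem 1.1. ∎

## 6. The degree formula

We now prove Theorem 1.2, following the scheme of [Li]. Choose $g$ in its conformal class so that, in normal coordinates in the uniformizing chart at each $P_i$, we have $\det g=1+O(r^6)$ and $R_g=O(r^2)$ [LP]. Write $\mathcal L=\mathcal L_g$, and give $W^{1,2}(M)$ the scalar product $\langle u,v\rangle=\int u\mathcal Lv$. For $0\le\tau\le1$ set
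$$F_\tau(u)=u-\mathcal L^{-1}(u_+^{3-\tau}).$$
The degree in Theorem 1.2 is that of the nonzero zeros of $F_0$ in $C^0(M)$. For $\tau>0$, degrees may equally be computed in $W^{1,2}$.

For fixed $\tau>0$, the nonzero zeros of $F_\tau$ have total degree $-1$. Indeed, the subcritical Liouville theorem [GS] bounds the solutions of $\mathcal Lu=u_+^{3-\tau}+\lambda$ for $\lambda\ge0$ in bounded intervals. There are none for large $\lambda$, and $0$ is a zero of $F_\tau$ of index $1$.

### 6.1. Blowing-up solutions

Let $U_s=\sqrt8\,s/(s^2+r^2)$, which solves $-\Delta U_s=U_s^3$ on $\mathbb R^4$. Let $\chi_i$ be a radial cut-off equal to $1$ near $P_i$. For $s\in(0,\infty)^I$ set
$$\varphi_i=\mathcal L^{-1}(\chi_iU_{s_i}^3),\qquad\varphi(s)=\sum_{i\in I}\varphi_i,\qquad Z_i=s_i\partial_{s_i}\varphi_i .$$

Let $u_j$ be an unbounded sequence of positive zeros of $F_{\tau_j}$, with $0\le\tau_j\to0$. The blow-up analysis of [Ma], extended to orbifolds in [JV, §§3–5], gives the following along a subsequence.

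- There are finitely many blow-up points, all isolated simple. At a singular blow-up point, the local maximum is the singular point itself.
- The local maxima are comparable to $m_j=\max u_j$, and $\tau_j=O(m_j^{-1})$.
- Near each blow-up point, $u_j$ is bounded by a multiple of the standard bubble of the same height, and converges to that bubble after rescaling.
- Away from these points, $m_ju_j$ converges to a positive combination $h$ of their Green's functions, and $A(h)\le0$ at each regular one.

The positive mass theorem for orbifolds [JV, Theorem 1.9] gives $A(h)>0$ at a regular point. So the blow-up set is $\{P_i\}_{i\in I}$ for some $I\neq\emptyset$. By dominated convergence, $\|u_j-\varphi(s_j)\|\to0$, with parameters in the range
$$|s|\to0,\qquad|s|\le C\min_is_i,\qquad0\le\tau\le C|s|.\tag{6.1}$$

### 6.2. Finite-dimensional reduction

We work in the range (6.1), for any fixed $C$. We have
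$$\varphi_i=\chi_iU_{s_i}+\sqrt8\,s_i\,(G_i-\chi_ir^{-2})+O(s_i^2)\tag{6.2}$$
uniformly, and the same holds after applying $s_i\partial_{s_i}$. To see this, note that $\mathcal L$ applied to the remainder is $O(s_i^3/(s_i^2+r^2))$, which is $O(s_i^2)$ in $L^3$.

Put $\varepsilon=|s|^2+\tau|\log|s||$, so that $\varepsilon^2=o(|s|^2+\tau)$. From (6.2), the bound $\|\chi_iU_{s_i}^2\|_{L^{4/3}}=O(s_i)$ and the Sobolev inequality, we get
$$\|F_\tau(\varphi)\|+\|F_\tau'(\varphi)Z_i\|=O(\varepsilon).$$

On $\mathbb R^4$, the operator $-\Delta-3U_1^2$ has one negative direction, which is radial. Its kernel is generated by dilations and translations, and no nonzero translation is $\Gamma_i$-invariant. Consequently, $F'_\tau(\varphi)$ restricted and projected to $\{Z_i\}^\perp$ is uniformly invertible, with Morse index $|I|$.

The contraction principle gives a unique small $\phi(s)\in\{Z_i\}^\perp$ such that $F_\tau(\varphi+\phi)\in\operatorname{span}\{Z_i\}$, and $\|\phi\|=O(\varepsilon)$. Zeros of $F_\tau$ near the family $\varphi(s)$ correspond to common zeros of the functions
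$$\mathcal E_i(s)=\langle F_\tau(\varphi+\phi),Z_i\rangle=\int_M\Big(\sum_{m\in I}\chi_mU_{s_m}^3-\varphi^{3-\tau}\Big)Z_i+O(\varepsilon^2).$$

By (6.2), near $P_i$ the difference $\varphi-U_{s_i}$ is $O(|s|)$. It equals $\sqrt8\,\nu_i^{-1}(\mathsf M_Is)_i+o(|s|)$ as $r,|s|\to0$. Integrals near $P_i$ carry a factor $\nu_i$. With $\dot U_s=s\partial_sU_s$, we have on $\mathbb R^4$
$$3\int U_s^2\dot U_s=4\pi^2\sqrt8\,s,\qquad\int U_s^3\dot U_s\log U_s=-\frac14\int U_1^4=-\frac{8\pi^2}3 .$$
Expanding $\varphi^{3-\tau}$ to first order in $\varphi-U_{s_i}$ and in $\tau$, we obtain
$$\mathcal E_i(s)=-32\pi^2\Big(s_i(\mathsf M_Is)_i+\frac{\nu_i}{12}\tau\Big)+o(|s|^2+\tau).\tag{6.3}$$

### 6.3. Proof of Theorem 1.2

The off-diagonal entries of $\mathsf M_I$ are positive. By the Perron–Frobenius theorem, $\mu_I$ has an eigenvector with positive entries, and no other eigenvalue does.

Consider a blowing-up sequence as in §6.1. If $\tau/|s|^2\to0$, then (6.3) gives a positive vector in the kernel of $\mathsf M_I$. This forces $\mu_I=0$, against the hypothesis. In particular, the solutions of $(\mathcal Y)$ are uniformly bounded. Since $\mathcal L>0$, their maxima are also bounded below, and compactness follows from the Harnack inequality and elliptic estimates.

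Equation (6.3) also excludes $|s|^2/\tau\to0$. Hence $s/\sqrt\tau$ converges to a critical point $y\in(0,\infty)^I$ of
$$\Psi_I(y)=-\frac12\,y\cdot\mathsf M_Iy-\frac1{12}\sum_{i\in I}\nu_i\log y_i .$$
All entries of $\mathsf M_Iy$ are then negative. Pairing with the positive eigenvector gives $\mu_I<0$, that is, $I\in\mathcal K$.

Conversely, for $I\in\mathcal K$ the function $\Psi_I$ is strictly convex and proper. It has exactly one critical point $y_I$, a nondegenerate minimum. By (6.3),
$$\tau^{-1}\mathcal E_i(\sqrt\tau\,y)\to32\pi^2\,y_i\,\partial_i\Psi_I(y)$$
uniformly near $y_I$, and the limit map has degree $1$ there. By the reduction property of the degree, the corresponding zeros of $F_\tau$ have total degree $(-1)^{|I|}$ for small $\tau>0$. The sign is that of the operator on $\{Z_i\}^\perp$.

The remaining nonzero zeros of $F_\tau$ stay bounded as $\tau\to0$. By homotopy invariance, their total degree equals the degree $\mathsf d$ of the solutions of $(\mathcal Y)$. Thus
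$$-1=\mathsf d+\sum_{I\in\mathcal K}(-1)^{|I|}=\mathsf d-\chi(\mathcal K).\qquad∎$$

**Example 6.1.** On a LeBrun orbifold, in the metric $g_0$, we have $G_i=(2k_i\sinh\rho_{p_i})^{-1}$. Near $p_i$,
$$V=\frac{k_i}{2\rho}+c_i+O(\rho),\qquad c_i=1-\frac{k_i}2+\sum_{m\ne i}k_m\Phi_{p_m}(p_i).$$
The distance from $P_i$ is therefore $\sqrt{2k_i\rho}\,\big(1+c_i\rho/(3k_i)+O(\rho^2)\big)$. Since $R_{g_0}(P_i)=0$, formula (2.5) gives $A_i=c_i/(3k_i^2)$.

So $\mathsf M$ is diagonally congruent to the matrix with diagonal entries $2c_i/(3k_i)$ and off-diagonal entries $1/\sinh d(p_i,p_m)$. Under $(H_D)$ with $D$ large, this matrix is negative definite by (5.1). Then $\mathcal K$ is a full simplex and the degree is zero, in agreement with Theorem 5.1.

Now take two monopoles of multiplicity $k\ge3$ at distance $d$, and set $\delta=(2-2/k)\sinh d-\cosh d$. The degree is $-1$ for $\delta<0$, it is $+1$ for $0<\delta<3$, and it is $0$ for $\delta>3$. A Yamabe metric exists in the first two ranges. By Theorem 5.1, none exists for $\frac12\log D\le d\le\log(k/D)$. For large $k$, both behaviours therefore occur within one family of self-dual classes on the same orbifold.

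The degree jumps at $\delta=3$, where neither mass vanishes. For bounds that are uniform in the data, the condition on individual masses in [JV, Theorem 1.11] must therefore be supplemented by one on the interactions. Only the local analysis and the positive mass theorem of that paper were used above.
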